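\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\FF}{\mathcal F}
\newcommand{\XX}{\mathcal X}
\newcommand{\ZZ}{\mathcal Z}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Th}{Th}
\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Elementary equivalence and analytic diffeomorphisms]{Elementary equivalence and groups of real-analytic diffeomorphisms}
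\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first order theory of the group of real-analytic diffeomorphisms of a closed connected manifold determines the manifold among closed connected manifolds, and distinguishes the group from all $C^r$ diffeomorphism groups with $r\le\infty$. This extends a theorem of Kim, Koberda and de la Nuez Gonz\'alez to the regularity $r=\omega$. Analytic groups have no elements of small support, so Rubin's reconstruction theory does not apply to them. We replace it by showing that arbitrarily small identity neighborhoods are existentially definable. It also follows that these groups are bi-interpretable, with parameters, with second order arithmetic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper establishes first order rigidity for groups of real-analytic diffeomorphisms of closed manifolds.

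All manifolds are second countable and of positive dimension, and \emph{analytic} means real-analytic. A closed smooth manifold carries a compatible analytic structure, which is unique up to analytic diffeomorphism~\cite{Morrey,Grauert}. We write $\Diff^r(M)$ for the group of $C^r$ diffeomorphisms of $M$, where $r=0$ refers to homeomorphisms and $r=\omega$ to analytic diffeomorphisms. Its identity component is $\Diff^r_0(M)$; thus $\Diff^\omega_0(M)$ consists of the analytic diffeomorphisms that are smoothly isotopic to the identity. The set of first order group sentences true in a group $G$ is denoted $\Th G$, and $G\equiv H$ means $\Th G=\Th H$. Our result is the following.

\begin{mainthm}
Let $r,s\in\{0\}\cup[1,\infty]\cup\{\omega\}$. Let $M$ be a closed connected smooth manifold, and let $N$ be a smooth manifold, which is also closed and connected if $s=\omega$. Suppose that
\[
\Diff^r_0(M)\le G\le\Diff^r(M),\qquad \Diff^s_0(N)\le H\le\Diff^s(N),
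\]
and that $G\equiv H$. Then $r=s$, and $M$ and $N$ are $C^r$ diffeomorphic.
\end{mainthm}

For $r,s\le\infty$ this is part (i) of the Main Theorem of Kim, Koberda and de la Nuez Gonz\'alez~\cite{KKN}, which we quote and do not reprove. What is new is every case in which one of the regularities is $\omega$.

\begin{rem}
There is no restriction on the dimension or on the topology of the closed manifolds. We do not treat analytic groups of noncompact manifolds, nor the analytic version of the volume-preserving part of~\cite{KKN}.
\end{rem}

The reconstruction of a smooth manifold from the isomorphism type of its diffeomorphism group goes back to Takens~\cite{Takens} and Filipkiewicz~\cite{Fil}. First order rigidity was proved for homeomorphism groups of compact manifolds in~\cite{KKN0}, and for diffeomorphism groups in~\cite{KKN}. More recently, Hanson, Koberda, de la Nuez Gonz\'alez and Rosendal~\cite{HKNR} showed that for homeomorphism groups of noncompact manifolds it is independent of ZFC, while Escayola and Nyberg-Brodda~\cite{ENB} detected finite regularities on spheres and projective spaces by finitely generated subgroups. The first order results all begin with Rubin's theorem~\cite{Rubin}, which recovers open sets from the elements supported in them. A nontrivial analytic diffeomorphism of a connected manifold has full support, so this starting point is unavailable here.

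\begin{cor}
The class of groups $\Diff^r_0(M)$, with $M$ closed and connected and $r\in\{0\}\cup[1,\infty]\cup\{\omega\}$, is first order rigid: two elementarily equivalent members are isomorphic. The same holds for the groups $\Diff^r(M)$.
\end{cor}

Let us call $G$ an \emph{analytic group on $M$} if $M$ is a closed connected analytic manifold and $\Diff^\omega_0(M)\le G\le\Diff^\omega(M)$. The new cases of the Main Theorem are exactly covered by the next two statements.

\begin{thmA}[Manifold recognition]\label{thm:A}
If an analytic group on $M$ is elementarily equivalent to an analytic group on $N$, then $M$ and $N$ are analytically diffeomorphic.
\end{thmA}

\begin{thmA}[Regularity detection]\label{thm:B}
Each analytic group satisfies a sentence that fails in every group $H$ with $\Diff^\infty_0(N)\le H\le\Homeo(N)$, for every smooth manifold $N$.
\end{thmA}

Both rest on an interpretability result. Throughout, \emph{definable} means definable with parameters, and second order arithmetic is taken in the form $(\R,+,\times,<,\Z)$.

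\begin{thm}\label{thm:interpret}
An analytic group on $M$ interprets its action on $M$, and is bi-interpretable with second order arithmetic, using parameters.
\end{thm}

Our substitute for Rubin's theorem is the following. Distances refer to a fixed embedding of $M$ in Euclidean space.

\begin{thm}\label{thm:nbhd}
Let $G$ be an analytic group on $M$ and let $\rho_0>0$. There is an existentially definable set $D\subseteq G$ which contains a neighborhood of the identity for the $C^\infty$ topology of $G$, and whose elements move each point by less than $\rho_0$.
\end{thm}

The set $D$ is defined by the solvability of finitely many conjugacy equations, which share one unknown $a$. Invariants of conjugacy force every solution $a$ to be uniformly close to the identity. The analytic work lies in showing that solutions persist when the coefficients are perturbed. For this we use H\"ormander's $L^2$ estimates~\cite{Hor} and an iteration in the style of Moser and Zehnder~\cite{Zehnder}. The idea of transporting an error along orbits by conjugation, and gaining from a rescaling, is adapted from Mather~\cite{Mather}. The use of bi-interpretability to exclude nonstandard models is familiar from finitely generated groups; see~\cite{Nies}.

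Section~\ref{s:stab} proves the stability of the conjugacy equations. In Section~\ref{s:def} we define, in turn, identity neighborhoods, points and arithmetic. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Sections~\ref{s:mfd} and~\ref{s:reg}.

\section{Stability of conjugacy equations}\label{s:stab}

We fix a closed connected analytic $n$--manifold $M$, analytically embedded in $\R^d$, and put $G_0=\Diff^\omega_0(M)$. Analytic functions and vector fields are $C^\infty$--dense among smooth ones, and $G_0$ is dense in $\Diff^\infty_0(M)$. Since analytic vector fields take arbitrary values on a finite set, $G_0$ is transitive on $M$, and is transitive on $k$--tuples of distinct points if $n\ge2$. A \emph{metric} is a smooth Riemannian metric, and metrics are compared as quadratic forms. We write $f_*=(f^{-1})^*$.

\subsection{Preliminaries on complex tubes}
Let $M_\C\subseteq\C^d$ be the local complexification of $M$. The nearest point projection extends to a holomorphic retraction $\pi$ of a neighborhood of $M$ in $\C^d$ onto $M_\C$, and $P(z)=D\pi(z)$ projects $\C^d$ onto $T_zM_\C$. A holomorphic map is \emph{real} if it commutes with complex conjugation. The functions
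\[
x(z)=\pi(\operatorname{Re}z),\qquad y(z)=P(x(z))\operatorname{Im}z
\]
identify a neighborhood of $M$ in $M_\C$ with a neighborhood of the zero section of $TM$. For a metric $\gamma$ and small $\delta>0$, put
\[
\Omega_\delta(\gamma)=\{z\in M_\C: |y(z)|_\gamma<\delta\}.
\]
A larger metric gives a thinner tube. In the following three facts, $\gamma$ is fixed and $C$ does not depend on the small widths.

\begin{enumerate}[(T1)]
\item Every $\bar\partial$--closed $L^2$ form $w$ of type $(0,1)$ on $\Omega_\delta(\gamma)$ equals $\bar\partial v$ with $\|v\|_{L^2}\le C\|w\|_{L^2}$. Indeed, $|y|^2_\gamma$ is strictly plurisubharmonic near the totally real submanifold $M$, so the tube is Stein. H\"ormander's estimate applies, with a fixed multiple of $|z|^2$ as a weight dominating the Ricci curvature; see~\cite{Hor} and \cite[VIII.6]{Dem}.
\item For $s'<s$, the $C^1$ norm of a holomorphic function on $\Omega_{s'}(\gamma)$ is at most $C(s-s')^{-n-1}$ times its $L^2$ norm on $\Omega_s(\gamma)$. This is Cauchy's estimate.
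\item Fix $F_0\in\Diff^\omega(M)$. Let $F$ be a real holomorphic map into $M_\C$, defined on a fiberwise convex neighborhood of $M$ in $\Omega_\delta(\gamma)$, and $\epsilon$--close there to $F_0$ in the $C^1$ norm. Then at $z=(x,y)$,
\[
|x(F(z))-F_0(x)|\le C(\epsilon+\delta),\qquad |y(F(z))-DF_0(x)y|\le C(\epsilon+\delta)|y|.
\]
For the second inequality, integrate along the path $t\mapsto(x,ty)$ and use $F(M)\subseteq M$.
\end{enumerate}

\begin{lem}\label{lem:smooth}
Fix a metric $\gamma$, a small $\delta>0$, a number $\lambda>1$ and $r\in\N$. There is $C_r$ such that every analytic map $U\colon M\to\R^\ell$ is a finite sum $\sum_{\nu\ge0}U^\nu$, where $U^\nu$ is real holomorphic on $\Omega_{\delta\lambda^{-\nu}}(\gamma)$ and has $C^1$ norm at most $C_r\lambda^{-r\nu}\|U\|_{C^{r+1}(M)}$ there.
\end{lem}

\begin{proof}
Let $u$ be $U\circ\pi$, multiplied by a fixed cutoff function on $\R^d$ that equals $1$ near $M$. The Jackson--Moser--Zehnder lemma \cite[Lemma 3]{Salamon} gives real entire maps $S_tu$, for $0<t\le1$, such that for $|\operatorname{Im}z|\le t$ and $|\mu|\le1$,
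\[
\Big|\partial^\mu S_tu(z)-\sum_{|\mu+\mu'|\le r+1}\partial^{\mu+\mu'}u(\operatorname{Re}z)\frac{(i\operatorname{Im}z)^{\mu'}}{\mu'!}\Big|\le C t^r\|u\|_{C^{r+1}}.
\]
Choose $K$ with $|\operatorname{Im}z|\le Ks$ on $\Omega_s(\gamma)$, and put $u_\nu=S_{K\delta\lambda^{-\nu}}u$. Once $\nu$ is large enough, depending on $U$, the holomorphic extension of $U\circ\pi$ satisfies the same estimate on $\Omega_{\delta\lambda^{-\nu}}(\gamma)$, by Taylor's theorem. For these $\nu$, replace $u_\nu$ by that extension. Take $U^0=u_0$ and $U^\nu=u_\nu-u_{\nu-1}$.
\end{proof}

\subsection{Admissible systems}

\begin{defn}\label{def:adm}
Let $f_j,h_j\in G_0$ and $k_j=h_jf_j$, for $1\le j\le m$. This system is \emph{admissible}, with compact \emph{walls} $W_j\subseteq M$, if there are metrics $\gamma_j$ such that:
\begin{enumerate}[(a)]
\item $k_{j*}\gamma_j>\gamma_j$ on $M\setminus\inte W_j$;
\item $\gamma_j>\gamma_i$ on $W_i$ whenever $i\ne j$;
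\item $f_{j*}\gamma_j>\gamma_i$ on $W_i$ for all $i,j$;
\item every orbit of $k_j$ meets $\inte W_j$.
\end{enumerate}
\end{defn}

Informally, (a) lets a conjugacy remove the singularities of the $j$--th equation below, except over $W_j$. There they are removed by the common unknown $a$. Conditions (b) and (c) ensure that this creates only singularities that are farther from $M$.

An \emph{arc} is an analytic family $e^t\in G_0$, $t\in\R$, with $e^0=\Id$. Its \emph{velocity} is the derivative at $t=0$.

\begin{prop}\label{prop:stab}
Let $(f_j,h_j)$ be an admissible system. For each $j$, let $\mathcal E_j$ be a set of arcs such that the $C^\infty$--closed span of their velocities contains all smooth vector fields supported in $\inte W_j$. Then there are arcs $e_{j1},\dots,e_{jl}\in\mathcal E_j$ and a $C^\infty$ neighborhood $\mathcal V$ of the identity with the following property. For all $p_j,q_j\in\mathcal V\cap G_0$, there are $a,c_j\in G_0$ and $t_j\in\R^l$ such that
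\begin{equation}\label{eq:main}
c_j\,\big(p_j\,e_j(t_j)\,h_j\,q_j\,a^{-1}f_j\,a\big)\,c_j^{-1}=k_j\qquad(1\le j\le m),
\end{equation}
where $e_j(t_j)=e_{j1}^{t_{j1}}\cdots e_{jl}^{t_{jl}}$.
\end{prop}

The rest of this section proves the proposition. For now we fix an arbitrary finite choice of arcs, possibly empty.

Choose smooth functions $\theta_j,\theta'_j\colon M\to(0,1]$ which equal $1$ near $W_j$ and near $M\setminus\inte W_j$ respectively, and which are very small outside slightly larger neighborhoods. Put $\alpha_j=\theta_j\gamma_j$ and $\beta_j=\theta'_j\gamma_j$. By (a)--(c), we can arrange that for some $\lambda>1$, everywhere on $M$,
\begin{equation}\label{eq:metrics}
\lambda^6\alpha_i<\gamma_j\quad(i\ne j),\qquad \lambda^6\alpha_i<f_{j*}\gamma_j,\qquad \lambda^6\beta_j<k_{j*}\gamma_j.
\end{equation}
Also fix a metric $\gamma_0$ such that $\lambda^6\gamma_0$ is less than all of $\gamma_j$, $f_{j*}\gamma_j$ and $k_{j*}\gamma_j$.

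Let $\XX_\delta$ be the real Hilbert space of tuples $\xi=(X_j,Y_j,t_j)_j$, where $t_j\in\R^l$, and $X_j,Y_j$ are real holomorphic $L^2$ vector fields on $\Omega_\delta(\alpha_j)$ and $\Omega_\delta(\beta_j)$ respectively. Let $\ZZ_\delta$ be the space of tuples $\zeta=(\zeta_j)_j$ of such fields on the tubes $\Omega_\delta(\gamma_j)$. A \emph{parameter} is a tuple $U=(U_j,U'_j)_j$ of real holomorphic maps $\Omega_\delta(\gamma_0)\to\C^d$. We call $\delta$ the \emph{level}, and write $\|\cdot\|_\delta$ for the $L^2$ norm and $|\cdot|_\delta$ for the $C^1$ norm on these tubes. Put
\[
a=\pi\Big(\Id+\sum_iX_i\Big),\quad c_j=\pi(\Id+Y_j),\quad p_j=\pi(\Id+U_j),\quad q_j=\pi(\Id+U'_j),
\]
\[
\varphi_j=a^{-1}f_ja,\qquad \psi_j=p_je_j(t_j)h_jq_j\varphi_j,
\]
and define, for $z\in\Omega_\delta(\gamma_j)$,
\[
\FF_j(\xi,U)(z)=P(z)\big(k_j^{-1}c_j\psi_j(z)-c_j(z)\big).
\]

We say that $(\xi,U)$ is \emph{small at level $\delta$} if $\delta\le\delta_0$ and $|\xi|_\delta+|U|_\delta<\epsilon$. The constants $\epsilon$ and $\delta_0$ are taken small enough for what follows, and constants $C$ will not depend on the level.

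Let us check that $\FF(\xi,U)\in\ZZ_\delta$ is defined for small pairs. The map $a$ is defined on $\Theta_\delta=\bigcap_i\Omega_\delta(\alpha_i)$, which contains $\Omega_\delta(\gamma_j)$. This set is fiberwise convex, and its path metric is comparable to the Euclidean distance, uniformly in $\delta$. So $a$ is injective on it. By (T3), $a(\partial\Theta_{\delta/\lambda})$ misses the connected set $\Theta_{\delta/\lambda^2}$, so $a^{-1}$ is defined on $\Theta_{\delta/\lambda^2}$ and maps it into $\Theta_{\delta/\lambda}$. Now (T3) and \eqref{eq:metrics} show that $f_ja$ maps $\Omega_\delta(\gamma_j)$ into $\Theta_{\delta/\lambda^2}$, and that
\begin{equation}\label{eq:inside}
\varphi_j(\Omega_\delta(\gamma_j))\subseteq\Theta_{\delta/\lambda},\qquad \psi_j(\Omega_\delta(\gamma_j))\subseteq\Omega_{\delta/\lambda}(\beta_j).
\end{equation}
For the same reason $p_j$ and $q_j$ are only evaluated in $\Omega_{\delta/\lambda}(\gamma_0)$. The two points subtracted in the definition of $\FF_j$ lie in $M_\C$ near $z$, where $P(z)$ is injective. Hence $\FF(\xi,U)=0$ implies \eqref{eq:main}.

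Let $L=L(\xi,U)\colon\XX_\delta\to\ZZ_\delta$ be the derivative of $\FF$ in $\xi$. For $\eta=(\dot X_j,\dot Y_j,\dot t_j)_j$ and $\dot X=\sum_i\dot X_i$, the chain rule gives
\begin{equation}\label{eq:L}
L_j\eta=A_j\dot X-B_j\dot Y_j+A'_j\,(\dot X\circ\varphi_j)+B'_j\,(\dot Y_j\circ\psi_j)+E_j\dot t_j.
\end{equation}
The coefficients are holomorphic and uniformly bounded on $\Omega_\delta(\gamma_j)$, and $A_j,B_j$ are $C\epsilon$--close to the identity of $T_zM_\C$. The maps $\varphi_j,\psi_j$ are injective, with Jacobians bounded below, so $L$ is uniformly bounded. For two small pairs we have
\begin{equation}\label{eq:lip}
\begin{aligned}
\|L(\xi,U)-L(\xi',U')\|_\delta&\le C\delta^{-n-1}\big(|\xi-\xi'|_\delta+|U-U'|_\delta\big),\\
\|\FF(\xi,U)-\FF(\xi,U')\|_\delta&\le C|U-U'|_\delta.
\end{aligned}
\end{equation}
To see this, differentiate along the segment joining the pairs. Apart from the two innermost maps $a(z)$ and $c_j(z)$, every variable map is evaluated at distance at least $\delta/C$ from the boundary of its tube, by \eqref{eq:inside}. There its second derivatives are at most $C/\delta$, and the derivatives of $\dot X$ and $\dot Y_j$ are at most $C\delta^{-n-1}\|\eta\|_\delta$. The innermost maps are evaluated at the fixed point $z$, so they need no such estimate.

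\subsection{The linearized equation}

\begin{lem}\label{lem:gain}
Let $(\xi,U)$ be small at level $\delta$, and let $\delta/\lambda\le s\le\delta$. Every $\zeta\in\ZZ_s$ can be written as $\zeta=L(\xi,U)\eta+\zeta'$, with $\eta\in\XX_s$, $\zeta'\in\ZZ_\delta$ and $\|\eta\|_s+\|\zeta'\|_\delta\le C\|\zeta\|_s$.
\end{lem}

\begin{proof}
Fix $j$. Choose a smooth function $\chi$ on $M$ such that $\theta_j=1$ near the support of $\chi$, and $\theta'_j=1$ near the support of $1-\chi$. Regard it as a function of $x(z)$. The form $\zeta_j\bar\partial\chi$ extends by zero to $\Omega_s(\theta_j\theta_j'\gamma_j)$, a tube containing $\Omega_s(\alpha_j)$ and $\Omega_s(\beta_j)$. Solve $\bar\partial v=\zeta_j\bar\partial\chi$ there, componentwise, using (T1). The fields
\[
\dot X_j=\chi\zeta_j-Pv,\qquad \dot Y_j=(\chi-1)\zeta_j-Pv
\]
are holomorphic on $\Omega_s(\alpha_j)$ and $\Omega_s(\beta_j)$ respectively, and $\dot X_j-\dot Y_j=\zeta_j$. Averaging with complex conjugation makes them real. Thus $(\dot X_j,\dot Y_j)\mapsto\dot X_j-\dot Y_j$ has a right inverse of norm at most $C$. Since $A_j$ and $B_j$ are close to the identity, a Neumann series solves
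\[
A_j\dot X_j-B_j\dot Y_j=\zeta_j
\]
with a uniform bound. Do this for each $j$, and put $\dot t_j=0$. The remaining terms of \eqref{eq:L} involve $\dot X_i$ for $i\ne j$, and the compositions $\dot X\circ\varphi_j$ and $\dot Y_j\circ\psi_j$. By \eqref{eq:metrics} and \eqref{eq:inside}, these are holomorphic on $\Omega_\delta(\gamma_j)$, with $L^2$ norm at most $C\|\eta\|_s$.
\end{proof}

\begin{lem}\label{lem:onto}
The arcs can be chosen so that $L(0,0)\colon\XX_{\delta_*}\to\ZZ_{\delta_*}$ is surjective for some $\delta_*\le\delta_0$.
\end{lem}

\begin{proof}
First use no arcs, and write $L^0=L(0,0)$, so that
\[
L^0_j\eta=\dot X-f_j^*\dot X+k_j^*\dot Y_j-\dot Y_j.
\]
Put $\delta_1=\delta_0/\lambda$. By Lemma~\ref{lem:gain} we have $\ZZ_{\delta_1}=L^0\XX_{\delta_1}+\ZZ_{\delta_0}$. The restriction map $\ZZ_{\delta_0}\to\ZZ_{\delta_1}$ is compact, so $L^0\XX_{\delta_1}$ is closed and of finite codimension in $\ZZ_{\delta_1}$.

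An arc of $\mathcal E_j$ with velocity $V$ contributes the vector $k_j^*V$ to the $j$--th component of the range of $L(0,0)$. Let $\mathcal R$ be spanned by all these vectors and by all $L^0\eta$ with $\eta$ analytic on $M$. In the $j$--th component, the $C^\infty$ closure of $\mathcal R$ contains $k_j^*Y-Y$ for every smooth $Y$. So it contains $(k_j^i)^*V$ for every $i\in\Z$ and every $V$ supported in $\inte W_j$. By (d) and a partition of unity, $\mathcal R$ is $C^\infty$--dense among all tuples of vector fields.

Choose $r$ with $\lambda^r>2C$, where $C$ is the constant of Lemma~\ref{lem:gain}. Decompose an analytic tuple $\zeta$ by Lemma~\ref{lem:smooth}, starting at level $\delta_1$, and apply $P$ to the summands. Then apply Lemma~\ref{lem:gain} $\nu$ times to the $\nu$--th summand. This shows that $\zeta$ is congruent modulo $\mathcal R$ to an element of $\ZZ_{\delta_1}$ of norm at most $C'\|\zeta\|_{C^{r+1}}$. Given an element of $\ZZ_{\delta_1}$, apply this to its difference from a $C^{r+1}$--close element of $\mathcal R$. We find that $\mathcal R\cap\ZZ_{\delta_1}$ is dense in $\ZZ_{\delta_1}$. It contains a closed subspace of finite codimension, so it is all of $\ZZ_{\delta_1}$.

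A basis for a complement of $L^0\XX_{\delta_1}$ can therefore be written using finitely many arcs and finitely many analytic $\eta$. Choose these arcs, and a sufficiently small level $\delta_*$. Then $L(0,0)\XX_{\delta_*}$ contains $\ZZ_{\delta_1}$. Repeated use of Lemma~\ref{lem:gain} gives $\ZZ_{\delta_*}=L^0\XX_{\delta_*}+\ZZ_{\delta_1}$, and we are done.
\end{proof}

\subsection{The iteration}
We now fix the arcs given by Lemma~\ref{lem:onto}.

\begin{lem}\label{lem:step}
There are $C_1\ge1$ and $\epsilon_1>0$ with the following property. Suppose that $\delta\le\delta_0$, that $|\xi|_\delta+|U|_\delta<\epsilon/2$ and that $\FF(\xi,U)=0$. Suppose that $L(\xi,U)$ has a right inverse of norm at most $\Lambda$ at level $\delta$, where $\Lambda\ge1$. If
\[
\rho:=|U'-U|_\delta\le\epsilon_1\delta^{2n+2}\Lambda^{-2},
\]
then there is $\xi'$ at level $\delta/\lambda$ such that $\FF(\xi',U')=0$ and $|\xi'-\xi|_{\delta/\lambda}\le C_1\Lambda\delta^{-n-1}\rho$. Moreover, $L(\xi',U')$ has a right inverse of norm at most $C_1\Lambda$ at level $\delta/\lambda$.
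\end{lem}

\begin{proof}
By Lemma~\ref{lem:gain}, $L(\xi,U)$ has a right inverse of norm at most $C\Lambda$ at each level $s\in[\delta/\lambda,\delta]$. By \eqref{eq:lip}, so does $L(\xi',U')$, with twice the bound, provided that
\begin{equation}\label{eq:near}
|\xi'-\xi|_s+\rho\le\delta^{n+1}/(C'\Lambda)
\end{equation}
for a suitable constant $C'$. Put $s_i=\delta/\lambda+2^{-i}(\delta-\delta/\lambda)$ and $\xi_0=\xi$. Let $\xi_{i+1}=\xi_i-R_i\FF(\xi_i,U')$, where $R_i$ is such a right inverse of $L(\xi_i,U')$ at level $s_i$. Write $\rho_i=\|\FF(\xi_i,U')\|_{s_i}$, so that $\rho_0\le C\rho$. By (T2), and by Taylor's formula with \eqref{eq:lip},
\[
|\xi_{i+1}-\xi_i|_{s_{i+1}}\le C(2^i/\delta)^{n+1}\Lambda\rho_i,\qquad
\rho_{i+1}\le C\,2^{(n+1)i}\delta^{-2n-2}\Lambda^2\rho_i^2.
\]
For small $\epsilon_1$, induction gives $\rho_i\le2^{-(n+2)i}\rho_0$. The increments then sum to at most $C\Lambda\delta^{-n-1}\rho$, so smallness and \eqref{eq:near} are preserved throughout. Let $\xi'$ be the limit.
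\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
Let $U=(p_j-\Id,q_j-\Id)_j$. Choose $r$ with $\lambda^{r-2n-2}\ge2C_1^2$, and write $U=\sum U^\nu$ as in Lemma~\ref{lem:smooth}, with levels $\delta_*\lambda^{-\nu}$. Start from the solution $(0,0)$ at level $\delta_*$, where Lemma~\ref{lem:onto} gives a right inverse of norm at most some $\Lambda_0\ge1$. At step $\nu$, add $U^\nu$ to the parameter, and apply Lemma~\ref{lem:step} with $\delta=\delta_*\lambda^{-\nu}$ and $\Lambda=C_1^\nu\Lambda_0$. Here $\rho\le C_r\lambda^{-r\nu}\|U\|_{C^{r+1}}$. By the choice of $r$, the required bound on $\rho$ holds at every step if $\|U\|_{C^{r+1}}$ is less than a fixed constant, and the increments of $\xi$ and of the parameter sum to $O(\|U\|_{C^{r+1}})$. After finitely many steps we obtain a small solution with parameter $U$, at a positive level. The maps $a$ and $c_j$ are analytic and $C^1$--close to the identity on $M$, so they lie in $G_0$.
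\end{proof}

\section{Three definability results}\label{s:def}

Let $G$ be an analytic group on $M$. A \emph{trapping region} for $g\in G$ is a nonempty compact set $T$ with $g(T)\subseteq\inte T$. It is \emph{proper} if $T\neq M$. For $S\subseteq M$, let $K_S\le G$ consist of the elements having the $1$--jet of the identity at each point of $S$.

A \emph{round ball} is a set $B=B(o,\rho)=\{x\in M:|x-o|\le\rho\}$ with $o\in M$ and $\rho$ small. Its boundary is the zero set of $\sigma_B=|x-o|^2-\rho^2$. The group $K_{\partial B}$ preserves $B$, and contains the flow of $\sigma_B^2V$ for every analytic vector field $V$. We will also use that the fixed points of $\exp(tV)$ are just the zeros of $V$ when $t\ne0$ is small.

\subsection{Defining identity neighborhoods}
We begin with a supply of admissible systems.

\begin{lem}\label{lem:walls}
Let $b_1,\dots,b_m\in G_0$ be nontrivial, and let $S\subseteq M$ be closed and nowhere dense. There are analytic vector fields $Z_j$, compact sets $W_j\subseteq M\setminus S$, metrics $\gamma_j$ and smooth functions $\tau_j$ such that:
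\begin{enumerate}
\item $\mathcal L_{Z_j}\gamma_j>0$ and $Z_j\tau_j>0$ on $M\setminus\inte W_j$;
\item on $W_i$ we have $\gamma_j>\gamma_i$ for $j\ne i$, and $b_{j*}\gamma_j>\gamma_i$ for all $j$.
\end{enumerate}
Moreover, for each $j$ we may require either one of the following: that the $1$--jet of $Z_j$ vanishes nowhere, or that no map $\exp(tZ_j)$ has a proper trapping region.
\end{lem}

\begin{proof}
The fixed sets of the $b_j$ are nowhere dense. So there is a ball $B_0\subseteq M\setminus S$ that is disjoint from every $b_j^{-1}(B_0)$.

If $n=1$, let the $W_j$ be disjoint closed intervals in $B_0$. Take $\gamma_j$ small on $W_j$, and large on the other $W_i$ and on $b_j^{-1}(B_0)$. In the arclength coordinate of $\gamma_j$, choose a periodic function $\tau_j>0$ with $\tau_j'>0$ off $\inte W_j$. Let $Z_j$ be an analytic approximation to $\tau_j\partial_x$. It has no zeros, and hence has both additional properties.

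Assume $n\ge2$. Let $Q=\prod_{i=1}^n[-4^{-i},4^{-i}]$, with the Euclidean metric $\mathbf e$. Choose $2m$ smooth embeddings $u_i,u'_i\colon Q\to B_0$ with disjoint images, and put $W_i=u_i(Q)\cup u'_i(Q)$. Condition (2) holds if, for each $j$, the pullback of $\gamma_j$ is less than $\mathbf e$ under $u_j$ and $u'_j$, and greater than $\mathbf e$ under the $4m-2$ embeddings
\[
u_i,\ u'_i\quad(i\ne j),\qquad b_j^{-1}u_i,\ b_j^{-1}u'_i\quad(1\le i\le m).
\]
These $4m$ embeddings have disjoint images. By the disc theorem~\cite{Palais}, an element of $\Diff^\infty_0(M)$ carries any other $4m$ disjoint embeddings of $Q$ to them, up to reflections of $Q$. It therefore suffices to construct $Z,\gamma,\tau$ for embeddings of our own choosing. We then transport $\gamma$ and $\tau$ by this diffeomorphism, and $Z$ by an approximation to it in $G_0$. This preserves the strict inequalities in (1), as well as the additional properties.

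Take an embedding $u'$ of $Q$ and a round ball $B\subseteq\inte u'(Q)$. By multiple transitivity, there is an analytic Morse function $\tau$ whose critical points all lie on $\partial B$. Let $Z=\nabla\tau$ if the first additional property is required, and $Z=\sigma_B^2\nabla\tau$ if the second is. In the latter case every orbit approaches $\partial B$ in both time directions. So for $t\ne0$, a trapping region $T$ of $\exp(tZ)$ meets $\partial B$. The boundary of $T$ contains no fixed point and $\partial B$ is connected, so $\partial B\subseteq\inte T$. Then every backward orbit enters $T$, whence $T=M$.

In both cases $Z\tau>0$ off $\inte u'(Q)$. Choose a chart disjoint from $u'(Q)$, with coordinates in $(-4m-2,2)\times(-1,1)^{n-1}$, in which $Z$ is a positive constant multiple of $\partial_1$. In this chart put
\[
u(x)=\tfrac12(x_n,x_1,\dots,x_{n-1}),\qquad v_\nu(x)=x-(\nu,0,\dots,0)\quad(1\le\nu\le4m-2).
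\]
The box $u(Q)$ is given by $|x_1|\le\frac124^{-n}$ and $|x_i|\le2\cdot4^{-i}$ for $i\ge2$. Choose a compactly supported function $\theta=\theta_1(x_1)\theta_2(x_2,\dots,x_n)$ with factors valued in $[0,1]$, as follows. The factor $\theta_1$ is nondecreasing for $x_1\le0$, equals $1$ on $[-4m,0]$, and vanishes for $x_1\ge4^{-n-1}$. The factor $\theta_2$ equals $1$ where all $|x_i|\le4^{-i}$, and is supported where all $|x_i|<2\cdot4^{-i}$. The semidefinite form $\gamma'=2\theta\,\mathbf e$ then satisfies
\[
v_\nu^*\gamma'=2\mathbf e,\qquad u^*\gamma'\le\tfrac12\mathbf e,\qquad u'^*\gamma'=0,\qquad \mathcal L_Z\gamma'\ge0\ \text{ off }\inte u(Q).
\]
For any metric $\gamma''$ and large $K$, we have $\mathcal L_Z(e^{K\tau}\gamma'')>0$ off $\inte u'(Q)$. Let $\gamma$ be $\gamma'$ plus a small positive multiple of $e^{K\tau}\gamma''$. This works, with $u,u'$ in the role of $u_j,u'_j$.
\end{proof}

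The next lemma turns conjugacy equations into geometric conditions.

\begin{lem}\label{lem:tests}
Consider a finite list of conditions on $a\in G$, with repetitions allowed. Assume that the $j$--th condition has one of the following forms, where $B=B_j$ and $B^*=B^*_j$ are round balls:
\begin{enumerate}[\rm(I)]
\item $a(\partial B)\cap\partial B^*=\varnothing$, where $B\cap B^*=\varnothing$;
\item $a(B)\cup B^*\ne M$, where $n\ge2$;
\item $a(B)\cap B\ne\varnothing$, where $n=1$.
\end{enumerate}
Then there is an admissible system $(f_j,h_j)$, with $W_j\cap\partial B_j=\varnothing$, having the following property. If $e\,h_ja^{-1}f_ja$ is conjugate in $G$ to $k_j$ for some $e\in K_{\partial B_j}$, then $a$ satisfies the $j$--th condition.
\end{lem}

\begin{proof}
For each condition choose a nontrivial $b=b_j\in G_0$. In case (I), take $b\in K_{\partial B}\cap K_{\partial B^*}$. In case (II), take $b$ to displace $B\cup B^*$ from itself, which is possible because this union lies in a smooth closed ball. In case (III), take $b$ with $b(M\setminus\inte B)\subseteq\inte B$; then $b^{-1}$ has the same property.

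Apply Lemma~\ref{lem:walls} with $S=\bigcup_j\partial B_j$. Require the first additional property in case (I), and the second otherwise. Dropping the index $j$, for small $\kappa>0$ define
\[
f=b\exp(-\kappa\vartheta Z),\qquad h=\exp(-\kappa(1-\vartheta)Z)\,b^{-1},
\]
where $\vartheta=\sigma_{B^*}^2/(\sigma_B^2+\sigma_{B^*}^2)$ in case (I), and $\vartheta=0$ otherwise. In charts, $k=hf=\Id-\kappa Z+O(\kappa^2)$ in the $C^1$ norm, and $f\to b$ as $\kappa\to0$. So $k_*\gamma=\gamma+\kappa\mathcal L_Z\gamma+O(\kappa^2)$, and $\tau\circ k^{-1}>\tau$ on the compact set $M\setminus\inte W$. Hence the system is admissible for small $\kappa$. Put $w=e\,h\,a^{-1}fa$.

In case (I) we have $f\in K_{\partial B^*}$ and $eh\in K_{\partial B}$. If $x\in\partial B$ and $a(x)\in\partial B^*$, then $w$ has the $1$--jet of the identity at $x$. For small $\kappa$, the map $k$ has no such point.

In the other two cases, $k=\exp(-\kappa Z)$ has no proper trapping region. If (II) fails, put $T=M\setminus\inte B$. Then
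\[
a(T)\subseteq B^*,\qquad f(B^*)\subseteq M\setminus B^*\subseteq a(B),\qquad eh(B)\subseteq M\setminus B,
\]
so $T$ is a proper trapping region for $w$. If (III) fails, then $a$ and $a^{-1}$ send $B$ into $M\setminus B$, while $f$ and $eh$ send $M\setminus B$ into $\inte B$. So $B$ is a proper trapping region for $w$.
\end{proof}

\begin{lem}\label{lem:small}
For each $\rho_0>0$ there is a finite list of conditions as in Lemma~\ref{lem:tests} which forces $a$ to move every point by less than $\rho_0$.
\end{lem}

\begin{proof}
Take a small $\rho$, and a maximal subset of $M$ whose points have mutual distances at least $\rho$. Let $\mathcal B$ be the family of balls of radius $\rho$ about these points. It covers $M$, and no member lies in the interior of another. Write $4B$ for the concentric ball of radius $4\rho$.

If $n=1$, impose (III) for all $B\in\mathcal B$. Then $a$ moves each point of a $2\rho$--dense set by at most $2\rho$. A sparser subset of this set has its cyclic order preserved by $a$, and so $a$ moves all points by $O(\rho)$.

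If $n\ge2$, impose (I) for all ordered pairs of disjoint members of $\mathcal B$. Impose (II) for all pairs $(4B,4B^*)$ with $B,B^*\in\mathcal B$. This list of conditions is invariant under $a\mapsto a^{-1}$. Let $B,B^*\in\mathcal B$ be disjoint. The balls $a(B)$ and $B^*$ have disjoint connected boundaries, and do not cover $M$. So they are disjoint, or one lies in the interior of the other.

Suppose that $|a(x)-x|>6\rho$, and choose members $B\ni x$ and $B^*\ni a(x)$ of $\mathcal B$. Replacing $a$ by $a^{-1}$ and exchanging the balls if needed, we have $a(B)\subseteq\inte B^*$. Let $\mathcal B'$ consist of the members of $\mathcal B$ that meet the connected set $M\setminus4B^*$. They are disjoint from $B^*$, they include $B$, and any two are joined by a chain of intersecting members of $\mathcal B'$.

Let $B_1,B_2\in\mathcal B'$ intersect, with $a(B_1)\subseteq\inte B^*$. Then $a(B_2)$ meets $B^*$. It cannot contain $B^*$ in its interior, since $B_1\not\subseteq\inte B_2$. So $a(B_2)\subseteq\inte B^*$. It follows that $a(M\setminus4B^*)\subseteq B^*$, which contradicts (II) for the pair $(4B^*,4B^*)$.
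\end{proof}

It remains to find arcs that lie in suitable definable sets.

\begin{lem}\label{lem:arcs}
For a round ball $B$ there is a set $\mathcal E$ of arcs such that:
\begin{enumerate}
\item each arc lies in an existentially definable subset of $K_{\partial B}$;
\item the closed span of the velocities contains all smooth vector fields supported in $M\setminus\partial B$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the arcs $[\exp(tV),w]$, where $w\in K_{\partial B}\cap G_0$, and $V=\sigma_B^2V_0$ for an analytic field $V_0$ with nondegenerate zeros. For small $t_0>0$, the map $\chi=\exp(t_0V)$ has the $1$--jet of the identity exactly on $\partial B$. So its centralizer preserves $\partial B$ and normalizes $K_{\partial B}$. The arc lies in the set $\{[z,w]:z\in G,\ z\chi=\chi z\}\subseteq K_{\partial B}$, proving (1).

The velocity is $V-w_*V$. Letting $w$ run through a flow, we see that the closed span contains $[\sigma_B^2V_0,\sigma_B^2V_1]$ for all analytic $V_1$. By density, it contains the bracket of any two smooth fields supported off $\partial B$. Now (2) follows from a partition of unity and the local identity $2u\partial_i=[\partial_i,x_iu\partial_i]-[x_i\partial_i,u\partial_i]$.
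\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nbhd}]
Take two copies $J_1,J_2$ of the list given by Lemma~\ref{lem:small} for $\rho_0/2$. Apply Lemma~\ref{lem:tests} to $J_1\sqcup J_2$. Then apply Proposition~\ref{prop:stab} to the resulting system, with the arcs given by Lemma~\ref{lem:arcs} for the balls $B_j$. The products $e_j(t_j)$ lie in an existentially definable set $\Delta_j\subseteq K_{\partial B_j}$. Writing $\sim$ for conjugacy in $G$, let $D$ be the set of $g\in G$ for which there are $a\in G$ and $e_j\in\Delta_j$ such that
\[
e_jh_j\,a^{-1}f_ja\sim k_j\quad(j\in J_1),\qquad g^{-1}e_jh_jg\,a^{-1}f_ja\sim k_j\quad(j\in J_2).
\]
By Proposition~\ref{prop:stab}, $D$ contains a $C^\infty$ neighborhood of the identity.

Conversely, let $g\in D$. The relations for $J_1$ show that $a$ moves points by less than $\rho_0/2$. After conjugation by $g$, those for $J_2$ read $e_jh_j(ag^{-1})^{-1}f_j(ag^{-1})\sim k_j$. So $ag^{-1}$ also moves points by less than $\rho_0/2$, and the theorem follows.
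\end{proof}

\subsection{Defining points}

\begin{lem}\label{lem:flow}
There are an analytic vector field $X$, with flow $\phi^t$, and distinct zeros $p,p'$ of $X$, such that:
\begin{enumerate}
\item $X$ has finitely many zeros and no other periodic orbits;
\item $\phi^t(x)=e^{-t}x$ in an analytic chart centered at $p$;
\item $p'$ is a source, and the basins of attraction of $p$ and of repulsion of $p'$ are dense;
\item the group $R=\{\phi^t:t\in\R\}$ is definable;
\item any two trapping regions of an element of $R$ intersect.
\end{enumerate}
\end{lem}

\begin{proof}
Take an analytic Morse function $F$ with a single local minimum $p$ and a single local maximum $p'$~\cite{Morse}. Take an analytic metric equal to the Hessian of $F$ at $p$. The field $-\nabla F$ has linear part $-\Id$ at $p$, so each direction at $p$ is the limiting direction of one gradient line. If $n\ge2$, choose points $x_0,\dots,x_n$ on gradient lines whose $n+1$ directions form a projective frame. Put $X=-\theta\nabla F$, where $\theta$ is the multiple of $\prod_i|x-x_i|^2$ with $\theta(p)=1$. If $n=1$, put $\theta=1$.

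Part (1) is clear, and (2) is Poincar\'e's linearization theorem. The complement of each basin is a finite union of immersed submanifolds of positive codimension, which gives (3). Hence a trapping region of $\phi^t$ contains $p$ if $t>0$, contains $p'$ if $t<0$, and equals $M$ if $t=0$. This proves (5).

Let $\nu$ be twice the factorial of the number of zeros of $X$, and let $z\in G$ commute with $\phi^1$. Then $z^\nu$ fixes every zero. In the chart at $p$ it commutes with a contracting homothety, so it is linear. For $n\ge2$ it preserves the set of points whose backward orbit tends to $x_i$, and near $p$ this set is a ray. The $n+1$ rays are in general position, so $z^\nu$ is a positive homothety near $p$. For $n=1$ the same holds because $\nu$ is even. By analytic continuation, $z^\nu\in R$. Thus $R$ is the set of $\nu$--th powers of elements of the centralizer of $\phi^1$.
\end{proof}

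The following lemma localizes Theorem~\ref{thm:nbhd}. In part (2), nothing is assumed about the elements outside of $O$.

\begin{lem}\label{lem:local}
For each nonempty open set $O\subseteq M$ there is a definable set $Y\subseteq G$ such that:
\begin{enumerate}
\item $g(O)\cap O\ne\varnothing$ for all $g\in Y$;
\item if $g_i\in G$ and $g_i\to\Id$ in $C^\infty$ on compact subsets of $O$, then $g_i\in Y$ for all large $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal C$ be the definable set of conjugates of elements of $R$. After conjugating the flow and rescaling its chart, we may assume that $O$ contains the coordinate ball $\{|x|\le4\}$ about $p$. Let $B=\{|x|\le2\}$. Choose a smooth radial function $\beta\ge0$, supported in $\{1<|x|<3\}$ and positive on $\partial B$. Then $v=\exp(\beta X)$ is supported in $O$, and has $B$ as a trapping region.

We claim that $v$ lies in the $C^\infty$ closure of $\mathcal C$. In the coordinate $u=-\log|x|$ we have $X=\partial_u$. For $s>0$, let $c$ be the radial map which is the identity outside $\{|x|<3\}$ and satisfies $c'(u)=s/(s+\beta(u))$. It is a homothety near $p$, so $c\in\Diff^\infty_0(M)$. It carries $(s+\beta)X$ to $sX$. Hence $c^{-1}\phi^sc=\exp((s+\beta)X)$, which tends to $v$ as $s\to0$. Approximating $c$ in $G_0$ proves the claim.

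By Theorem~\ref{thm:nbhd}, there is a definable set $\Sigma=Dv'$, with $v'\in G_0$ close to $v$, having two properties. Each of its elements has $B$ as a trapping region, and it contains $G\cap\mathcal N$ for some open $C^\infty$ neighborhood $\mathcal N$ of $v$. Put
\[
Y=\{g\in G:\ ghg^{-1}\in\Sigma\text{ for some }h\in\mathcal C\cap\Sigma\}.
\]
For such $g$ and $h$, both $B$ and $g^{-1}(B)$ are trapping regions of $h$. They intersect by Lemma~\ref{lem:flow}(5), which proves (1). In (2), we have $g_ivg_i^{-1}\to v$ on all of $M$, since $v$ is compactly supported in $O$. Once $g_ivg_i^{-1}\in\mathcal N$, any $h\in\mathcal C$ sufficiently close to $v$ shows that $g_i\in Y$.
\end{proof}

From now on we identify $R$ with $(\R,+)$.

\begin{prop}\label{prop:points}
There is a definable set $I\subseteq\R$ which is bounded below and contains $[0,\infty)$. The stabilizer $G_p$ is definable.
\end{prop}

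\begin{proof}
Choose a small open ball $O$ whose closure lies both in a coordinate ball about $p$ and in the basin of repulsion of $p'$. Let $Y$ be given by Lemma~\ref{lem:local}, and put
\[
I_g=\{t\in\R:\phi^{-t}g\phi^t\in Y\}.
\]
If $g\in K_{\{p\}}$, then $\phi^{-t}g\phi^t(x)=e^tg(e^{-t}x)$ converges to the identity on $O$ as $t\to\infty$. So $I_g$ contains all large $t$. On the other hand, $t\in I_g$ implies that $g(\phi^tO)$ meets $\phi^tO$, and the sets $\phi^tO$ shrink to $p$ as $t\to\infty$ and to $p'$ as $t\to-\infty$. So $I_g$ is bounded above if $g(p)\ne p$, and bounded below if $g(p')\ne p'$.

Choose $g\in K_{\{p\}}$ moving $p'$, and let $I$ be a suitable translate of $I_g$. The set
\[
\Pi=\{g\in G: I_g\text{ contains a translate of }I\}
\]
is definable, and $K_{\{p\}}\subseteq\Pi\subseteq G_p$. Choose $w_1,w_2\in K_{\{p\}}$ whose only common fixed point is $p$. For instance, use short time flows of $|x-p|^2V_i$, where $V_1,V_2$ have no common zero. Then $g\in G_p$ if and only if $g^{-1}w_1g$ and $g^{-1}w_2g$ both lie in $\Pi$.
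\end{proof}

Thus $G$ interprets its action on $M=G/G_p$.

\subsection{Interpreting second order arithmetic}
We use the standard facts that continuous maps between Euclidean spaces can be uniformly coded by real numbers in $(\R,+,\times,<,\Z)$, and that all Borel sets are definable there; see~\cite{Kechris}.

\begin{proof}[Proof of Theorem~\ref{thm:interpret}]
Fix a point $x_*$ with $X(x_*)\ne0$. The sets
\[
F_g=\{t\in\R: g\text{ fixes }\phi^t(x_*)\}\qquad(g\in G)
\]
form a definable family. It includes every finite set $F\subseteq\R$: take $g$ in the flow of $\prod_{t\in F}|x-\phi^t(x_*)|^2X$.

A subset of $\R$ is bounded above if and only if it misses a translate of $I$. We have $t\le0$ if and only if some $F_g$ contains $0$, is bounded above, and satisfies $(F_g\cap I)+t\subseteq F_g$. So the order is definable. For $t>0$, we have $s\in\N t$ if and only if $s$ belongs to each $F_g$ which contains $0$ and is closed under adding $t$ to its elements less than $s$. So the groups $\Z t$ are uniformly definable.

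Multiplication is now obtained in the spirit of~\cite{Robinson}. Irrationality of $t$ is a definable condition, and for irrational $t$ and $k\in\Z$,
\[
s=kt\iff s\in\Z t\ \text{ and }\ s+k\in\Z(t+1).
\]
Every real number is a sum of two irrationals, so $(k,t)\mapsto kt$ is definable on $\Z\times\R$. For $t>0$, we have $u=st$ if and only if the inequalities $k<ls$ and $kt<lu$ are equivalent for all integers $k$ and $l>0$. Hence $(\R,+,\times,<,\Z)$ is definable on the set $R$.

By density of $G_0$, there are conjugates $\phi_1,\dots,\phi_n$ of the flow $\phi$ whose generators are independent at $x_*$. The definable continuous map
\[
(t_1,\dots,t_n)\longmapsto\phi_1^{t_1}\cdots\phi_n^{t_n}(x_*)
\]
covers a neighborhood of $x_*$, so finitely many of its translates cover $M$. Viewed as maps into $\R^d$, these translates are also definable in arithmetic. It follows that the inclusion $G/G_p=M\to\R^d=R^d$ is definable in $G$.

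Consequently the relation ``$t$ codes a continuous map $\R^d\to\R^d$ whose restriction to $M$ is $g$'' is definable in $G$. Conversely, $G$ is a Borel subset of $C(M,M)$, so these codes interpret $G$ in arithmetic. The coding relation is a definable isomorphism from the resulting copy of $G$ to $G$. The continuous map $t\mapsto\phi^t$ is definable in arithmetic, and gives the other required isomorphism.
\end{proof}

The proof shows that there is a definable map from a subset of $R$ onto $G$. Since real numbers code sequences of real numbers, we obtain:

\begin{cor}\label{cor:countable}
For each analytic group $G$ there is a formula $\psi(x;\bar u)$ such that every countable subset of $G$ is defined by $\psi(x;\bar u)$ for some tuple $\bar u$ in $G$.
\end{cor}

\section{Manifold recognition}\label{s:mfd}

We first treat isomorphic groups, and then reduce elementary equivalence to that case. We use two classical theorems. By Bochner and Montgomery~\cite{BM} (see also \cite[Chapter V]{MZ}), a continuous action of $\R$ by analytic diffeomorphisms is the flow of an analytic vector field. By Grabowski~\cite{Grab}, an isomorphism between the Lie algebras of all analytic vector fields on two analytic manifolds is induced by an analytic diffeomorphism.

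\begin{lem}\label{lem:iso}
Let $G$ and $H$ be analytic groups on $M$ and $N$. If there is an isomorphism $\Phi\colon G\to H$, then $M$ and $N$ are analytically diffeomorphic.
\end{lem}

\begin{proof}
We claim that if $g_i\to\Id$ uniformly on a fixed complex neighborhood of $M$, then $\Phi(g_i)\to\Id$ uniformly on $N$. The argument follows Pettis~\cite{Pettis}.

Let $D\subseteq H$ be given by Theorem~\ref{thm:nbhd}. Countably many right translates of $D$ cover $H$, since $H$ is separable. The preimage of each translate is existentially definable in $G$, and $G$ is Borel in the Polish group $\Diff^\infty(M)$. So these preimages are $\boldsymbol\Sigma^1_1$ sets.

Fix a tube whose closure lies in the given complex neighborhood. Let $E$ be a small open ball about $0$ in the separable Banach space of real holomorphic vector fields on the tube that extend continuously to its closure. The map $V\mapsto\pi(\Id+V)$ sends $E$ continuously into $G$. Since $\boldsymbol\Sigma^1_1$ sets have the Baire property, there is $h\in H$ such that
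\[
A=\{V\in E:\Phi(\pi(\Id+V))\in Dh\}
\]
is comeager in some ball $E'\subseteq E$. In the coordinate $V$, left multiplication by $g_i$ is a map $T_i$ for which $T_i-\Id$ tends to zero in the Lipschitz norm, by Cauchy's estimates. For large $i$ it is thus an open embedding, and $T_i(E')$ meets $E'$. Hence $T_i(A)$ meets $A$, which gives $\Phi(g_i)\in DD^{-1}$. As $\rho_0$ was arbitrary, the claim follows.

For an analytic field $V$ on $M$, the claim shows that $t\mapsto\Phi(\exp tV)$ is a continuous action on $N$. It is therefore the flow of an analytic field $\Phi_*V$. For analytic $V,V'$ and small $t>0$, the products
\[
\big(\exp(tV/i)\exp(tV'/i)\big)^i,\qquad \big[\exp(\sqrt{t/i}\,V),\exp(\sqrt{t/i}\,V')\big]^i
\]
converge, uniformly on a complex neighborhood of $M$, to the time $t$ maps of $V+V'$ and of $\pm[V,V']$; the sign depends only on conventions. The same formulae hold on $N$. By the claim, $\Phi_*$ preserves sums and brackets, and it clearly preserves scalar multiples. Its inverse is $(\Phi^{-1})_*$, so Grabowski's theorem applies.
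\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $G\equiv H$ be analytic groups on $M\subseteq\R^d$ and on $N$. We first describe $M$ by finite data. Choose a finite union $\mathcal O\supseteq M$ of rational open balls, with closure in the domain of $\pi$. Choose a rational $\eta>0$ so small that every map $\mathcal O\to\R^d$ within $2\eta$ of $\pi$ in the $C^1$ norm restricts to an embedding of $M$. Choose a polynomial map $\pi_0$ with rational coefficients within $\eta$ of $\pi$ in this norm.

We use the formulae constructed for $G$ in Theorem~\ref{thm:interpret}, together with the formula $\psi$ that Corollary~\ref{cor:countable} gives \emph{for $H$}. Consider the sentence asserting that, for some values of the parameters in the former formulae, the following hold.
\begin{enumerate}
\item The formulae define an ordered field $R'$ on a subset of the group, an additive subgroup $Z'\subseteq R'$ with least positive element $1$, a set $M'\subseteq(R')^d$, and a faithful action of the group on $M'$.
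\item Every nonempty bounded subset of $R'$ defined by an instance of $\psi$ has a supremum.
\item In the sense of $(R',Z')$, the set $M'$ is a closed connected analytic $n$--dimensional submanifold, and the group acts by analytic diffeomorphisms, among which are all those isotopic to the identity.
\item In the same sense, there is a $C^1$ map $\mathcal O\to M'$ within $\eta$ of $\pi_0$ in the $C^1$ norm.
\end{enumerate}
In (3) and (4), maps are quantified over through their real codes. This sentence is true in $G$, with the intended parameters. In particular (2) holds there, whatever $\psi$ may define in $G$. So the sentence is true in $H$.

In $H$, condition (2) says that every nonempty bounded countable subset of $R'$ has a supremum. So $R'$ is Archimedean and complete, and $(R',Z')\cong(\R,\Z)$. Conditions (3) and (4) thus have their usual meaning. By (3), $H$ is isomorphic to an analytic group on $M'$. By (4), there is a $C^1$ embedding $M\to M'$. It is a diffeomorphism, since both manifolds are closed, connected and $n$--dimensional, and it can be approximated by an analytic one. Finally, $M'$ is analytically diffeomorphic to $N$ by Lemma~\ref{lem:iso}.
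\end{proof}

\section{Regularity detection}\label{s:reg}

The sentence that detects analyticity expresses a weak form of the identity theorem.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $G$ be an analytic group. Consider the sentence asserting that, for some parameters, the formulae of Theorem~\ref{thm:interpret} satisfy the following.
\begin{enumerate}
\item They define a subgroup $R$, a field structure on $R$ whose addition is the group law, and a map from a subset of $R$ onto the whole group.
\item For all group elements $a,b$, the set
\[
T=\{z\in R:[zaz^{-1},b]=1\}
\]
either equals $R$, or satisfies $\mu T\cap T\subseteq\{0\}$ for some nonzero $\mu\in R$.
\end{enumerate}
In $G$, with the intended parameters, $T$ is the common zero set of a family of analytic functions on $\R$. So it is all of $\R$ or is countable, and the sentence is true.

Suppose that it is also true in a group $H$ with $\Diff^\infty_0(N)\le H\le\Homeo(N)$. Give $H$ the compact--open topology, which makes it a second countable topological group. By (1), the subgroup $R$ is uncountable. Choose a nontrivial $z_0\in R$, and a closed ball $B$ in the interior of $N$ with $z_0(B)\cap B=\varnothing$. Choose a nontrivial $a\in H$ supported in $B$. Then choose $b\in H$, supported in $z_0(B)$, which does not commute with $z_0az_0^{-1}$.

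We have $z_0\notin T$, so (2) provides an element $\mu$. On the other hand, $T$ contains every $z\in R$ with $z(B)\cap z_0(B)=\varnothing$. In additive notation, it follows that $T\supseteq O-O$ for some neighborhood $O$ of $0$ in $R$. Countably many translates of $O$ cover $R$. As $R$ is uncountable, there are $u\ne u'$ lying in a common translate such that $\mu u$ and $\mu u'$ also lie in a common translate. Then $\mu(u-u')$ is a nonzero element of $\mu T\cap T$, a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
If neither $r$ nor $s$ is $\omega$, the statement is proved in~\cite{KKN}. If exactly one of them is $\omega$, then Theorem~\ref{thm:B} contradicts $G\equiv H$. If $r=s=\omega$, then Theorem~\ref{thm:A} applies.
\end{proof}

\end{document}
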